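\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\Ca}{\mathsf C}
\newcommand{\e}{\mathsf e}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The transition probabilities of the KPZ equation}
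\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an exact formula for the joint law, at any fixed time and finitely many points, of the solution of the KPZ equation started from an arbitrary finite superposition of narrow wedges. These laws determine the transition probabilities of the equation. The formula is a positive temperature counterpart of the Matetski--Quastel--Remenik formula for the KPZ fixed point. It is a series whose $k$th term is built from two matrix elements of the $k$-particle quantum Toda lattice, one for the initial condition and one for the observable, and we show that this term is $O(\exp(-ck^{5/3}))$. The proof starts from a new formula for the log-gamma polymer with several sources and several sinks. We pass to the KPZ equation with specially chosen random boundary data, and then remove the randomness by a completeness argument. Convergence of the series comes from a Coulomb energy estimate on contours that depend on $k$.
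\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction, main results, and proof ideas}

The Kardar--Parisi--Zhang (KPZ) equation defines a Markov process on height functions. It has been known to be exactly solvable since 2010, but the solutions describe the height at one point for a few special initial conditions. Much more is known at zero temperature. For TASEP and the KPZ fixed point, Matetski, Quastel and Remenik \cite{MQR} computed the joint law at any number of points from a general initial condition, that is, the transition probabilities.

Our starting point is the work of Corwin and Hegde \cite{CH} on $q$-pushTASEP, where this gap is visible. They prove a tail bound by means of an identity of Imamura, Mucciconi and Sasamoto \cite{IMS1} which turns a positive temperature observable into a zero temperature one. That identity concerns one particle and the step initial condition, and the extensions suggested in \cite{CH} are to other special data. The $q$-pushTASEP degenerates to the log-gamma polymer \cite{MP}, which in turn degenerates to the KPZ equation. In this paper we obtain exact formulas for these two limiting models in which neither the observable nor the initial condition is concentrated at one point.

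We begin with the objects that enter the formulas.

\subsection{Principal objects and models}

\subsubsection{Notation}
For tuples $v,w$ of complex numbers and a function $F$ of one variable, write
\[
\Sigma v=\sum_i v_i,\qquad F(v)=\prod_iF(v_i),\qquad \Gamma(v-w)=\prod_{i,j}\Gamma(v_i-w_j).
\]
An inequality between real parts of tuples is meant for all entries. For $\lambda\in\C^k$ put
\[
s(\lambda)=\prod_{i\ne j}\frac1{\Gamma(\lambda_i-\lambda_j)},\qquad [d\lambda]=\frac{d\lambda_1\cdots d\lambda_k}{(2\pi \mathrm i)^k\,k!}.
\]
Vertical lines are oriented upwards. For $v,w\in\C^k$, Cauchy's determinant formula gives
\begin{equation}\label{e.m}
\m(v,w):=s(v)s(w)\Gamma(v-w)\Gamma(w-v)=\det\Big[\frac1{w_i-v_j}\Big]\det\Big[\frac{\pi}{\sin\pi(v_i-w_j)}\Big].
\end{equation}
Throughout, $t>0$ is fixed and $\e(z)=e^{tz^3/6}$.

\subsubsection{The KPZ equation}
The solution of the KPZ equation is $\log Z(t,x)$, where $Z$ solves the stochastic heat equation $\partial_tZ=\frac12\partial_x^2Z+Z\xi$ with space-time white noise $\xi$. Let $Z_t(x,y)$ be the solution started from $\delta_y$, all $y$ sharing the same noise. The solution started from a measure $g$ is $\int Z_t(x,y)g(dy)$. We write
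\[
\langle f,Z_tg\rangle=\iint Z_t(x,y)f(dx)g(dy),
\]
and $\check g$ for the reflection of $g$ in the origin. We use the following standard facts (see \cite{AJRS}). The mean of $Z_t(x,y)$ is the heat kernel, the field is continuous in $L^1$, and as fields in $(x,y)$
\begin{equation}\label{e.shear}
Z_t(x,y)\overset d=Z_t(x+r,y+r)\overset d=e^{c(x-y)+tc^2/2}Z_t(x+tc,y),\qquad r,c\in\R.
\end{equation}

\subsubsection{Overlap functions}
Let $\cS$ be an open vertical strip, possibly of infinite width. A list $\varphi_1,\dots,\varphi_m$ of zero-free holomorphic functions on $\cS$ is \emph{admissible} if each $\varphi_l/\varphi_{l+1}$ decays at least exponentially as $|\Im z|\to\infty$, uniformly on closed substrips of finite width.

\begin{definition}\label{d.overlap}
The \emph{overlap} of an admissible list is, for $v,w\in\cS^k$ with $\Re v>\Re w$,
\begin{equation}\label{e.overlap}
O(v,w)=\frac1{\Gamma(v-w)}\int\prod_{l=1}^m\Gamma(\lambda^{l-1}-\lambda^l)\frac{\varphi_l(\lambda^l)}{\varphi_l(\lambda^{l-1})}\prod_{l=1}^{m-1}s(\lambda^l)[d\lambda^l].
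\end{equation}
Here $\lambda^0=v$, $\lambda^m=w$, and the other $\lambda^l\in\C^k$ run over vertical lines with $\Re\lambda^0>\dots>\Re\lambda^m$. For a measure $f=\sum_{l=1}^mu_l\delta_{x_l}$ with $u_l>0$ and $x_1>\dots>x_m$, we write $O^f$ for the overlap of
\[
\varphi_l(z)=u_l^{\,z}\,e^{x_lz^2/2}.
\]
\end{definition}

Lemma~\ref{l.continuation} shows that $O$ extends holomorphically to $\cS^k\times\cS^k$, so $O^f$ is entire. Constant factors in the $\varphi_l$ do not matter, and a factor $F$ common to all of them multiplies $O$ by $F(w)/F(v)$. Up to explicit factors, $O^f$ is a matrix element for $k$ Brownian particles with Toda interaction, the top one being killed softly at the ``times'' $x_l$; compare \eqref{e.chain}.

\subsection{Main results}

Let $f$ and $g$ be positive measures with $m$ and $m'$ atoms, $1\le m,m'<\infty$. Put
\[
c_0=\frac{\max\operatorname{supp}g-\min\operatorname{supp}f}{t},\qquad L=\operatorname{diam}\operatorname{supp}f+\operatorname{diam}\operatorname{supp}g .
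\]
Fix an integer $M\ge1+2L/t$ and a small $\eps>0$. For $w\in(c_0+\eps+\mathrm i\R)^k$, let $\mathcal C_w$ consist of the line $c_0-\eps-M+\mathrm i\R$ and small positively oriented circles around the points $w_j-n$, for $1\le j\le k$ and $1\le n\le M$. Set $T_0=1$ and
\begin{equation}\label{e.Tk}
T_k(f,g)=\int_{(c_0+\eps+\mathrm i\R)^k}\int_{\mathcal C_w^k}\m(v,w)\,\frac{\e(w)}{\e(v)}\,O^f(v,w)\,O^{\check g}(v,w)\,[dv][dw].
\end{equation}

\begin{theorem}\label{t.main}
There is $\eps_0>0$, depending only on $m$ and $m'$, such that for all $\eps\le\eps_0$, all $t>0$, and all $f,g$ as above,
\begin{equation}\label{e.main}
\E\exp\big(-e^{t/24}\langle f,Z_tg\rangle\big)=\sum_{k=0}^\infty T_k(f,g).
\end{equation}
Once the residues at the circles are evaluated, the integrals \eqref{e.Tk} converge absolutely. Moreover $|T_k(f,g)|\le C\exp(-ck^{5/3})$ for some $C,c>0$ independent of $k$.
\end{theorem}

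As the masses of $f$ vary, \eqref{e.main} is the joint Laplace transform of $Z(t,x_1),\dots,Z(t,x_m)$ for the initial condition $g$. It determines the transition probabilities from general initial data.

\begin{corollary}\label{c.general}
Let $g\neq0$ be a positive measure with $\int e^{-\delta y^2}g(dy)<\infty$ for all $\delta>0$, and let $g_n=\sum_{|j|\le n^2}g([\frac jn,\frac{j+1}n))\,\delta_{j/n}$. Then
\[
\E\exp\big(-e^{t/24}\langle f,Z_tg\rangle\big)=\lim_{n\to\infty}\sum_{k=0}^\infty T_k(f,g_n).
\]
\end{corollary}

Indeed, $\langle f,Z_tg_n\rangle\to\langle f,Z_tg\rangle$ in $L^1$ by dominated convergence.

\begin{remark}[Two checks]
For $f=u\delta_0$ and $g=\delta_0$ we have $O^fO^{\check g}=u^{\Sigma w-\Sigma v}$, and \eqref{e.main} is the Fredholm expansion of the narrow wedge formula \cite{ACQ}. For general $f$, Lemma~\ref{l.roots} gives
\[
O^f(z-\tfrac12,z+\tfrac12)=\int e^{xz}f(dx),\qquad O^f(z-1,z+1)=\iint e^{(x+x')z-|x-x'|/2}f(dx)f(dx').
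\]
So the first circle in $T_1$ contributes $-e^{t/24}\E\langle f,Z_tg\rangle$, and the second involves the two-particle bound state of the delta Bose gas. The function $O^f$ continues the overlaps of $f$ with Bethe states to complex string lengths $w_i-v_i$, which explains its name.
\end{remark}

\begin{remark}[What is not proved]
Our constants depend on the number of atoms. We do not prove that the limit in Corollary~\ref{c.general} can be taken term by term.
\end{remark}

Our second result concerns the log-gamma polymer. Take real row parameters $a=(a_1,\dots,a_N)$ and column parameters $b_j>\max a$, $j\in\Z$. Site $(j,i)$ carries an independent weight whose reciprocal is Gamma$(b_j-a_i)$. Let $Z(p\to p')$ be the sum, over up-right paths from $p$ to $p'$, of the product of the weights on the path. Fix $T\ge N$. Take sources $(g_j)_{j\le0}$ and sinks $(f_j)_{j\ge T}$, both nonnegative, finitely supported and nonzero, and put
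\[
\cZ=\sum_{j,j'}g_jf_{j'}Z\big((j,1)\to(j',N)\big).
\]
Let $O_f$ be the overlap of the functions $f_j^{\,z}\prod_{p=T+1}^{j}\Gamma(b_p-z)$ with $f_j>0$, listed by decreasing $j$. Let $O_g$ be the overlap of the functions $g_j^{\,z}\prod_{p=j}^{-1}\Gamma(b_p-z)$ with $g_j>0$, listed by increasing $j$.

\begin{theorem}\label{t.loggamma}
For any $c<\min a$,
\begin{equation}\label{e.loggamma}
\E e^{-\cZ}=\int_{(c+\mathrm i\R)^N}\Gamma(a-\lambda)\prod_{p=0}^T\frac{\Gamma(b_p-\lambda)}{\Gamma(b_p-a)}\;O_f(a,\lambda)\,O_g(a,\lambda)\,s(\lambda)[d\lambda].
\end{equation}
\end{theorem}

With one source and one sink this is the formula of Corwin, O'Connell, Sepp\"al\"ainen and Zygouras \cite{COSZ}.

\subsection{Exact formulas at positive temperature}

\subsubsection{One point and special initial data}
The narrow wedge one-point law was found in \cite{ACQ,SS,CLR,Dot}. Formulas for half-Brownian and Brownian data were proved in \cite{CQ,BCFV}, and flat data were treated by the replica method in \cite{CL}. Imamura, Mucciconi and Sasamoto \cite{IMS2,IMS3} explained the determinants for step data through free fermions. Our series reduces to their type of determinant, on two vertical lines, when the overlaps factorize.

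\subsubsection{Several points}
Prolhac and Spohn \cite{PS} studied the narrow wedge two-point law by replicas, under a factorization assumption. Nguyen and Zygouras \cite{NZ} obtained two-point formulas for the log-gamma polymer with one source. Their series contain cross terms made of gamma functions, and their asymptotic analysis is formal. Dimitrov \cite{Dim} controlled similar cross terms for two points in the stochastic six-vertex model with step data, in a range of parameters. These are the closest earlier results that we know. They all have a single source, and so does the time reversal of any one-point problem. The symmetries of the equation give no such reduction when $f$ and $g$ both have several atoms.

\subsubsection{General initial data}
The Plancherel theory of \cite{BCPS} gives moments for general initial data, but the moments of $Z$ grow too fast to determine its law. Convergence to the KPZ fixed point for general data was proved in \cite{QS,Vir} without finite-time formulas. To our knowledge no formula for the transition probabilities at finite time has appeared before.

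\subsection{Proof ideas}

\subsubsection{Several sources and sinks}
Geometric RSK intertwines the log-gamma polymer with a Toda chain through a kernel $K$. This handles several sinks, provided the incoming column of partition functions has a special law. At zero temperature, Dieker and Warren \cite{DW} reached general initial data by inverting the corresponding kernel. We do not need an explicit inverse. We show that $K$ is injective, and that two Gelfand--Tsetlin patterns glued along their edges give a product of Baxter operators. Theorem~\ref{t.loggamma} follows from these two facts.

\subsubsection{Random boundary data}
We do not take a direct limit of \eqref{e.loggamma}. We first give the sources and sinks random masses, distributed as partition functions of the strict-weak polymer \cite{CSS,OO}. A Yang--Baxter relation shows that the averaged overlap has the form $R(w)/R(v)$. The averaged formula is then a Fredholm determinant, whose KPZ limit is easy. These laws of the masses form a complete family, so the averaging can be undone \emph{after} the limit. The result is \eqref{e.main} with each atom replaced by an O'Connell--Yor polymer of drift $-\theta$. These polymers concentrate on the atoms as $\theta\to\infty$.

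\subsubsection{Convergence of the series}
The $k$th term contains order $k^2$ gamma factors, so a crude bound loses $e^{Ck^2}$. When all variables lie in a strip of width $\eps$, we show that the gamma factors cost $\eps^2$ times a count of close pairs, while Cauchy determinants gain $\eps$ times the same count. A thin strip, however, leaves $\e(w)/\e(v)$ too little decay to offset the Gaussian growth of the overlaps. So we use the thin strip only up to height $H$, at a cost $e^{CH^3}$. A variable above that height contributes $e^{-cH^2}$, which pays for a crude bound if $H^2\gg k\log k$. Repulsion and confinement give $e^{-ck^{5/3}}$. Since $\frac32<\frac53$, the choice $H\asymp k^{0.51}$ meets both requirements.

\subsection{A remark on the zero temperature limit}
This remark is formal and is not used below. As $t\to\infty$ the variables are of order $t^{-1/3}$, and $\Gamma(z)$ becomes $1/z$. The right side of \eqref{e.crossed} then becomes a $k\times k$ determinant. Its entries are inclusion--exclusion sums for a Brownian motion to hit one of the wedges. The series becomes $\det(I-K^fK^g)$ for two hitting kernels, which is the shape of the formula in \cite{MQR}.

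\section{Continuation of the overlap functions}

The integral \eqref{e.overlap} has $v$ to the right of $w$, while \eqref{e.Tk} has the opposite order. In this section we continue the overlaps and expand them in the new region. For $v,w\in\C^k$ put
\[
D(v,w)=\sum_{i,j}|\Im(v_i-w_j)|-\sum_{i<j}|\Im(v_i-v_j)|-\sum_{i<j}|\Im(w_i-w_j)|.
\]
This equals $\int(\#\{i:\Im v_i\le y\}-\#\{i:\Im w_i\le y\})^2dy$, so it is nonnegative. By Stirling's formula, in a strip of finite width and at a fixed distance from the poles,
\begin{equation}\label{e.stirling}
\Big|\frac{\prod_{l=1}^m\Gamma(\lambda^{l-1}-\lambda^l)\prod_{l=1}^{m-1}s(\lambda^l)}{\Gamma(v-w)}\Big|\le \mathrm{poly}\cdot\exp\Big(\frac\pi2\Big[D(v,w)-\sum_{l=1}^mD(\lambda^{l-1},\lambda^l)\Big]\Big),
\end{equation}
where $\mathrm{poly}$ denotes a polynomial in the moduli of the variables. In particular \eqref{e.overlap} converges absolutely.

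\subsection{Holomorphy}

\begin{lemma}\label{l.continuation}
The overlap extends holomorphically to $\cS^k\times\cS^k$. On each closed substrip of finite width,
\begin{equation}\label{e.crude}
|O(v,w)|\le\mathrm{poly}\cdot e^{\pi D(v,w)/2}\,|\varphi_m(w)/\varphi_1(v)|.
\end{equation}
If admissible lists converge locally uniformly to an admissible list, with uniform exponential decay of the ratios, then their overlaps converge pointwise.
\end{lemma}

\begin{proof}
Fix a closed substrip containing $w$. Suppose first that $w_i-w_j\notin\Z$ for $i\ne j$, and that $\Re v>\Re w$. Move the contours of $\lambda^{m-1},\dots,\lambda^1$, in this order, to lines on the left of the substrip, keeping their order and avoiding the sets $w_i+\Z$. The poles crossed are simple and lie in the sets $w_i-\Z_{\ge0}$. Since $s$ vanishes when two arguments differ by an integer, at most one entry of each $\lambda^l$ is fixed in a given class $w_i+\Z$.

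We obtain a finite sum of integrals. Each depends on $v$ only through $\Gamma(v-\lambda^1)/(\Gamma(v-w)\varphi_1(v))$. This is holomorphic to the right of the new lines, because $\Gamma(z+j)/\Gamma(z)$ is a polynomial. By \eqref{e.stirling} each integral satisfies \eqref{e.crude}, uniformly if the differences $w_i-w_j$ stay at distance $\delta$ from $\Z$.

A general $w$ is the centre of a small torus on which the differences do so, with $\delta$ depending only on $k$ and the substrip. Cauchy's integral over this torus reproduces $O(v,w)$ when $v$ lies to the right of it. It therefore gives the continuation and the bound for all $v$. The last claim follows from the same representation by dominated convergence.
\end{proof}

\subsection{Pairs at integer distance}
For a finite set $\mathcal R\subset\C$, whose elements we call \emph{roots}, write $O(v,w\mid\mathcal R)=O(v\cup\mathcal R,\,w\cup(\mathcal R+1))$.

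\begin{lemma}\label{l.roots}
\emph{(a)} For $\zeta\in\cS$ we have $O(v\cup\{\zeta\},w\cup\{\zeta\})=O(v,w)$.

\emph{(b)} Let $\cS'\subset\cS$ be an open substrip. Suppose that the roots have distinct imaginary parts, and that for each root $\zeta$ the points $\zeta,\zeta+1$ lie in $\cS$ on the same side of $\cS'$. Then for $v,w$ in $\cS'$,
\[
O(v,w\mid\mathcal R)=\sum_{\ell:\mathcal R\to\{1,\dots,m\}}\ \prod_{\zeta}\frac{\varphi_{\ell(\zeta)}(\zeta+1)}{\varphi_{\ell(\zeta)}(\zeta)}\prod_{\ell(\zeta)<\ell(\zeta')}\frac{\zeta'-\zeta+1}{\zeta'-\zeta}\;O^{\ell}(v,w),
\]
where $O^\ell$ is the overlap on $\cS'$ of the functions
\[
\varphi^\ell_j(z)=\varphi_j(z)\prod_{\ell(\zeta)<j}(z-\zeta)\prod_{\ell(\zeta)>j}(z-\zeta-1)^{-1}.
\]
\end{lemma}

\begin{proof}
Both parts are clear for $m=1$, and we use induction on $m$. If $O'$ is the overlap of $\varphi_2,\dots,\varphi_m$, then
\begin{equation}\label{e.onestep}
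O(v,w)=\int\prod_i\frac{\Gamma(v_i-\lambda_i)\Gamma(\lambda_i-w_i)}{\Gamma(v_i-w_i)}\prod_{i\ne j}\kappa_{ij}\;\frac{\varphi_1(\lambda)}{\varphi_1(v)}\,O'(\lambda,w)[d\lambda],
\end{equation}
where
\[
\kappa_{ij}=\frac{\Gamma(v_i-\lambda_j)\Gamma(\lambda_i-w_j)}{\Gamma(v_i-w_j)\Gamma(\lambda_i-\lambda_j)}.
\]
The bound \eqref{e.crude} for $O'$ justifies the contour shifts below. By analyticity we may assume that the given $v$ and $w$ lie to the right and to the left of the $\lambda$-line, and that this line avoids the integer translates of the roots.

Consider an additional pair $(v_*,w_*)$ that is to end up on the left of the line. Continue in $v_*$ across the line. The integral that remains on the line carries the factor $1/\Gamma(v_*-w_*)$. The residue at $\lambda_*=v_*+j$ carries $(-1)^j(v_*-w_*)_j/j!$, where $(x)_j=x(x+1)\cdots(x+j-1)$, and only one entry of $\lambda$ can be fixed in this way. When $w_*=v_*$, only $\lambda_*=v_*$ survives. When $w_*=v_*+1$, only $\lambda_*\in\{v_*,w_*\}$ survive. Each surviving term has coefficient $1$. For a pair on the right of the line, continue in $w_*$ instead, with the same result.

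Now $\kappa_{ij}=1$ if $\lambda_i=v_i$ or $\lambda_j=w_j$, and (a) follows. If $v_i=\zeta$ and $\lambda_i=\zeta+1$, then $\kappa_{ij}=(w_j-\zeta)/(\lambda_j-\zeta)$. If $\lambda_j=\zeta'$ and $w_j=\zeta'+1$, then $\kappa_{ij}=(v_i-\zeta'-1)/(\lambda_i-\zeta'-1)$. If both hold, $\kappa_{ij}=(\zeta'-\zeta+1)/(\zeta'-\zeta)$. Give the label $\ell(\zeta)=1$ to the roots with $\lambda_*=\zeta+1$. By (a) they drop out of $O'$. The induction hypothesis applied to the other roots gives (b).
\end{proof}

\subsection{An expansion in the opposite order}
Let $\Ca(v,w)=\det[1/(v_i-w_j)]$. For finitely supported signed measures of total mass zero on $|\Re z|<\frac12$, put
\[
B(\mu,\mu')=\iint\log\Gamma(1+z-z')\,\mu(dz)\mu'(dz').
\]
Let $\mu_l=\sum_i(\delta_{\lambda_i^l}-\delta_{\lambda_i^{l-1}})$ and $\mu=\sum_l\mu_l$. Writing $\Gamma(z)=\Gamma(1+z)/z$ in \eqref{e.m} and \eqref{e.overlap} gives
\begin{gather}
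|\m(v,w)|^{1/2}=|\Ca(v,w)|\,e^{-\Re B(\mu,\mu)/2},\label{e.mhalf}\\
\Ca(v,w)O(v,w)=\int\prod_{l=1}^m\Ca(\lambda^{l-1},\lambda^l)\;\Xi\prod_{l=1}^{m-1}[d\lambda^l],\qquad
\Xi=e^{\sum_{i<j}B(\mu_i,\mu_j)}\prod_{l=1}^m\frac{\varphi_l(\lambda^l)}{\varphi_l(\lambda^{l-1})}.\label{e.rational}
\end{gather}
The factor $\Xi$ has no poles in this strip, and decays exponentially in the integration variables as in \eqref{e.stirling}.

A \emph{scheme} is a pair of decompositions $v=\bigsqcup_IV_I$ and $w=\bigsqcup_IW_I$ with $|V_I|=|W_I|$, indexed by the nonempty $I\subset\{1,\dots,m\}$. For each $I$ take tuples $V_I=\lambda^{I,0},\lambda^{I,1},\dots,\lambda^{I,m}=W_I$ of equal length, with $\lambda^{I,l}=\lambda^{I,l-1}$ for $l\notin I$. The tuples $\lambda^{I,l}$ with $l\in I\setminus\{\max I\}$ are called \emph{free}. Put $\lambda^l=\bigcup_I\lambda^{I,l}$.

\begin{lemma}\label{l.crossed}
Let the list be admissible on $|\Re z|<\frac12$, and let $-\frac12<\Re v<c_1<\dots<c_{m-1}<\Re w<\frac12$. Then
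\begin{equation}\label{e.crossed}
\Ca(v,w)O(v,w)=\sum_{\mathrm{schemes}}\pm\int\prod_I\prod_{l\in I}\Ca(\lambda^{I,l-1},\lambda^{I,l})\;\Xi\prod_{\mathrm{free}}[d\lambda^{I,l}].
\end{equation}
A free tuple $\lambda^{I,l}$ runs over $\Re z=c_l$, and the sign is that of the permutation matching each $V_I$ with $W_I$ in order.
\end{lemma}

\begin{proof}
First let $k=1$, and let $\Xi$ be any holomorphic function with exponential decay. We show by induction on $m$ that the integral $J_m(v,w)$ in \eqref{e.rational} satisfies \eqref{e.crossed}, and that its only singularity is a simple pole at $v=w$, with residue the value $\Xi(w,\dots,w)$.

Write $J_m(v,w)=\int(v-\lambda)^{-1}J_{m-1}(\lambda,w)[d\lambda]$. Moving the line to the left of $w$ gives the claim about the pole. Moving $v$ and $w$ across the line gives
\[
J_m(v,w)=\int_{\Re\lambda=c_1}\frac{J_{m-1}(\lambda,w)}{v-\lambda}[d\lambda]+J_{m-1}(v,w)+\frac{\Xi(w,\dots,w)}{v-w}.
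\]
These terms account for the sets $I\supsetneq\{1\}$, the sets $I\not\ni1$, and $I=\{1\}$.

For general $k$, the function $\Xi$ is symmetric in each $\lambda^l$. So \eqref{e.rational} equals
\[
\sum_{\sigma\in S_k}\operatorname{sgn}\sigma\int\Xi\,\prod_{i=1}^k\prod_{l=1}^m\frac1{\lambda_i^{l-1}-\lambda_i^l}\prod_{i=1}^k\prod_{l=1}^{m-1}\frac{d\lambda_i^l}{2\pi\mathrm i},\qquad\lambda^m_i=w_{\sigma(i)}.
\]
Apply the case $k=1$ to each $i$, and symmetrize again among the indices that receive the same set $I$.
\end{proof}

\section{The log-gamma polymer with several sources and sinks}

Here we prove Theorem~\ref{t.loggamma} and construct the random boundary data.

\subsection{Whittaker functions}
Define a kernel from $\R^j$ to $\R^{j-1}$, and the Baxter kernel on $\R^N$, by
\begin{align*}
Q^j_a(x,x')&=\exp\Big(a(\Sigma x-\Sigma x')-\sum_{i<j}\big(e^{x_i'-x_i}+e^{x_{i+1}-x_i'}\big)\Big),\\
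\cQ_b(x,x')&=\exp\Big(b(\Sigma x-\Sigma x')-\sum_{i\le N}e^{x_i-x_i'}-\sum_{i<N}e^{x'_{i+1}-x_i}\Big).
\end{align*}
For $a\in\C^N$ and a function $h$ on $(0,\infty)^N$, put
\[
K_ah(x^N)=\int h\big(e^{x_1^1},\dots,e^{x_1^N}\big)\prod_{j=1}^NQ^j_{a_j}(x^j,x^{j-1})\,dx^1\cdots dx^{N-1}.
\]
The Whittaker function is $\psi_a=K_a1$. Let $W_u$ be multiplication by $\exp(-ue^{x_1})$, let $x^*=(-x_N,\dots,-x_1)$, and let $L^2_c=L^2(\R^N,e^{-2c\Sigma x}dx)$. We use five known facts.

\begin{itemize}
\item[(W1)] $\psi_\lambda$ is symmetric in $\lambda$, and $\psi_\lambda(x^*)=\psi_{-\lambda}(x)$. The transform $\hat\rho(\lambda)=\int\rho\,\psi_{-\lambda}\,dx$ is unitary from $L^2_c$ onto the symmetric functions in $L^2((c+\mathrm i\R)^N,s(\lambda)[d\lambda])$. See \cite[Section 2]{OSZ}.

\item[(W2)] $\int W_u\psi_v\,\psi_{-w}\,dx=u^{\Sigma w-\Sigma v}\Gamma(v-w)$ for $u>0$ and $\Re v>\Re w$ \cite{Sta,OSZ}.

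\item[(W3)] $\cQ_b\psi_\lambda=\Gamma(b-\lambda)\psi_\lambda$ for $\Re\lambda<b$. For $c<b$, the operator $\cQ_b$ is bounded on $L^2_c$ and multiplies the transform by $\Gamma(b-\lambda)$ \cite{GLO,COSZ}.

\item[(W4)] Let $\Pi_b$ be the Markov operator of one polymer column: $X_i\mapsto\tilde X_i=\omega_i(X_i+\tilde X_{i-1})$, with $\tilde X_0=0$ and independent $1/\omega_i\sim\mathrm{Gamma}(b-a_i)$. Then $K_a\Pi_b=\Gamma(b-a)^{-1}\cQ_bK_a$. This is the intertwining of \cite[Section 3]{COSZ}, applied to functions of the first diagonal.

\item[(W5)] Let $a,\gamma\in\R^N$ with $a_i+\gamma_j>0$. Let $G_{\tau,i}\sim\mathrm{Gamma}(\gamma_\tau+a_{\tau-i+1})$ be independent, $1\le i\le\tau\le N$, and put
\begin{equation}\label{e.strictweak}
Y_j=\sum_{1\le\tau_1<\dots<\tau_j\le N}\ \prod_{i=1}^jG_{\tau_i,i}.
\end{equation}
Then $\int\psi_\gamma\,W_1K_ah\,dx=\prod_{i,j}\Gamma(a_i+\gamma_j)\cdot\E h(Y_N,\dots,Y_1)$.
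\end{itemize}

Fact (W5) combines two results on geometric RSK applied to an $N\times N$ inverse-gamma matrix $(w_{ij})$. The law of the output $(t_{ij})$ is given in \cite[Section 3]{OSZ}. By \cite[Proposition 2.1]{OO}, applied to the first $N-j+1$ columns, $1/t_{j1}=Y_j$ with $G_{\tau,i}=1/w_{N+1-\tau,\,\tau-i+1}$.

By (W1) and (W2), $W_u$ acts on transforms through the kernel $u^{\Sigma\lambda'-\Sigma\lambda}\Gamma(\lambda-\lambda')$, where $\Re\lambda'<\Re\lambda$. Let each $\mathcal P_l$ be a product of operators $\cQ_b/\Gamma(b-v)$ with $b>\Re v$, nonempty for $l<m$. Then (W3) gives, for $\Re v>\Re w$,
\begin{equation}\label{e.chain}
\big(\mathcal P_mW_{u_m}\cdots\mathcal P_1W_{u_1}\psi_v\big)^\wedge(w)=\Gamma(v-w)\,O(v,w).
\end{equation}
Here $\varphi_l(z)=u_l^z\prod\Gamma(b-z)$, the product being over the Baxter operators to the left of $W_{u_l}$.

\subsection{Injectivity and gluing}
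Call a measurable function $h$ on $(0,\infty)^N$ \emph{moderate} if, for some $C$,
\[
|h(X)|\le C\exp\big(C\log^3(2+\Sigma X)\big)\prod_i(1+X_i^{-1})^C.
\]

\begin{lemma}\label{l.injective}
Let $a\in\R^N$ and let $h$ be moderate. Then $W_uK_ah\in L^2_c$ for all $u>0$ and all sufficiently negative $c$. If $K_ah=0$ almost everywhere, then $h=0$ almost everywhere.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, $e^{-2c\Sigma x}|W_uK_ah|^2\le\psi_{a-2c}W_{2u}K_a|h|^2$. After a translation of $x$, (W5) expresses the integral of the right side as the expectation of a moderate function of \eqref{e.strictweak}. This is finite once the shape parameters are large.

The second claim is trivial for $N=1$. For $N>1$, fix $x_1$, put $u=e^{-x_1}$, and let $\rho=W_uK_{(a_1,\dots,a_{N-1})}[h(\cdot,e^{x_1})]$, a function on $\R^{N-1}$. Comparing the kernels $Q^N$ and $\cQ$ gives
\[
K_ah(x)=e^{a_Nx_1}(\cQ_{a_N}\rho)(x_2,\dots,x_N).
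\]
By the first claim $\rho\in L^2_c$ for some $c<a_N$, and $\cQ_{a_N}$ is injective there by (W3). So $\rho=0$ for almost every $x_1$, and induction finishes the proof.
\end{proof}

\begin{lemma}\label{l.glue}
Let $a'=(a_N,\dots,a_1)$. Apply $K_a$ in $X$ and $K_{a'}$ in $X'$ to the function
\[
p(X,X')=\exp\Big(-\sum_{i=1}^NX_iX'_{N+1-i}\Big).
\]
The value of the result at $(x,x')$ is $(\cQ_{a_1}\cdots\cQ_{a_N})(x',x^*)$.
\end{lemma}

\begin{proof}
Let $(x^j)$ and $(x'^j)$ be the two arrays of integration variables, with $x^N=x$ and $x'^N=x'$. Concatenate them to $r^j=((x^j)^*,x'^{N-j})\in\R^N$, so that $r^0=x'$ and $r^N=x^*$. Comparing exponents term by term,
\[
\cQ_{a_j}(r^{j-1},r^j)=Q^j_{a_j}(x^j,x^{j-1})\;Q^{N+1-j}_{a_j}(x'^{N+1-j},x'^{N-j})\;\exp\big(-e^{x^j_1+x'^{N+1-j}_1}\big).
\]
Multiply over $j$ and integrate over $r^1,\dots,r^{N-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.loggamma}]
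Cut the paths where they leave column $T$. Then $e^{-\cZ}=p(\mathbf X,\mathbf X')$ for the independent random vectors
\[
\mathbf X_i=\sum_jg_jZ((j,1)\to(T,i)),\qquad \mathbf X'_{N+1-i}=f_T\mathbf 1_{i=N}+\sum_{j>T}f_jZ((T+1,i)\to(j,N)).
\]
Put $h_f(X)=\E p(X,\mathbf X')$ and $h_g(X')=\E p(\mathbf X,X')$, and write $\bar\cQ_j=\cQ_{b_j}/\Gamma(b_j-a)$. By the Markov property and (W4), used for $g$ in the lattice rotated by a half turn,
\begin{align*}
\Phi_f&:=K_ah_f=W_{f_T}\bar\cQ_{T+1}W_{f_{T+1}}\bar\cQ_{T+2}\cdots\psi_a,\\
\Phi_g&:=K_{a'}h_g=\bar\cQ_T\cdots\bar\cQ_0W_{g_0}\bar\cQ_{-1}W_{g_{-1}}\cdots\psi_a .
\end{align*}
Both lie in $L^2_c$, and their transforms are given by \eqref{e.chain}. Define $\rho$ by
\[
\hat\rho(\lambda)=\frac{\hat\Phi_g(\lambda)}{\Gamma(a-\lambda)}=O_g(a,\lambda)\prod_{p=0}^T\frac{\Gamma(b_p-\lambda)}{\Gamma(b_p-a)}.
\]
By \eqref{e.crude}, $|s(\lambda)|^{1/2}|O_g(a,\lambda)|\le\mathrm{poly}\cdot\exp(\frac\pi2N\sum_i|\Im\lambda_i|)$. As $T+1>N$, it follows that $\rho\in L^2_c$. By (W3), $\cQ_{a_1}\cdots\cQ_{a_N}\rho=\Phi_g$.

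We claim that
\begin{equation}\label{e.hg}
h_g(X')=\int\rho(x^*)\,K_a[p(\cdot,X')](x)\,dx.
\end{equation}
Since $0\le K_a[p(\cdot,X')]\le W_{X_1'}\psi_a$, Cauchy--Schwarz and (W2) bound the right side by $C(X_1')^{Nc-\Sigma a}$. So it is moderate, and it is continuous on $\{X'\ge0:X'_1>0\}$. By Lemma~\ref{l.glue} its image under $K_{a'}$ is $\cQ_{a_1}\cdots\cQ_{a_N}\rho=K_{a'}h_g$. Lemma~\ref{l.injective} now gives \eqref{e.hg}.

Put $X'=\mathbf X'$ in \eqref{e.hg} and take expectations. By (W1),
\[
\E e^{-\cZ}=\int\rho(x^*)\Phi_f(x)\,dx=\int\hat\rho(\lambda)\hat\Phi_f(\lambda)s(\lambda)[d\lambda],
\]
which is \eqref{e.loggamma}.
\end{proof}

\subsection{Random masses}\label{s.random}
Fix $\theta\ge2$ and $n\ge1$. For $Y=(Y_0,\dots,Y_n)$ with $Y_0>0$ and $Y_j\ge0$, let $O_Y$ be the overlap of the functions $Y_j^z\,\Gamma(\theta-z)^j$ with $Y_j>0$, listed by decreasing $j$. For $\gamma\in(\theta,\infty)^n$, let $\E_\gamma$ denote expectation when $Y_0=1$ and $Y_1,\dots,Y_n$ are given by \eqref{e.strictweak} with $N=n$ and $a_i=-\theta$. Put
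\[
R_\gamma(z)=\prod_{\tau=1}^n\frac{\Gamma(\theta-z)}{\Gamma(\gamma_\tau-z)}.
\]

\begin{proposition}\label{p.random}
\emph{(a)} If $h$ is moderate and $\E_\gamma h(Y_n,\dots,Y_1)=0$ for all $\gamma$ with large entries, then $h=0$ almost everywhere.

\emph{(b)} We have $\E_\gamma O_Y(v,w)=R_\gamma(w)/R_\gamma(v)$ when $\Re w<\Re v<\theta$. The same holds when $-\frac12<\Re v<0<\Re w<\frac12$ and $\Ca(v,w)\ne0$.
\end{proposition}

\begin{proof}
(a) Let $\rho=W_1K_{(-\theta,\dots,-\theta)}h$. The integral $\int\rho\,\psi_\gamma$ is holomorphic for $\Re\gamma$ large, and by (W5) it vanishes for real $\gamma$. So $\hat\rho$ vanishes on a line $\Re\lambda=c$ with $\rho\in L^2_c$. Hence $\rho=0$, and Lemma~\ref{l.injective} applies.

(b) For a single parameter $\gamma>\theta$ we have the operator identity
\begin{equation}\label{e.YB}
\cQ_\theta W_u\cQ_\gamma=\cQ_\gamma W_u\cQ_\theta\,(1+ue^{x_1})^{\theta-\gamma}=\E\big[\cQ_\gamma W_u\cQ_\theta W_{uG}\big],\qquad G\sim\mathrm{Gamma}(\gamma-\theta).
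\end{equation}
This is proved by the substitution that gives the commutativity of Baxter operators \cite{GLO}. The kernel of the left side at $(x,x')$ is
\[
e^{\theta\Sigma x-\gamma\Sigma x'}\prod_{i=1}^k\int_\R\exp\big((\gamma-\theta)y-A_ie^{-y}-B_ie^y\big)dy,
\]
where $A_i=e^{x_i}+e^{x'_{i+1}}$ and $B_i=e^{-x'_i}+e^{-x_{i-1}}$, with the conventions $e^{x'_{k+1}}=0$ and $e^{-x_0}=u$. Substitute $y\mapsto\log(A_i/B_i)-y$, and use $\prod_iA_i/B_i=e^{\Sigma x+\Sigma x'}/(1+ue^{x_1'})$.

Let $\Phi_Y=W_{Y_0}\cQ_\theta W_{Y_1}\cdots\cQ_\theta W_{Y_p}\psi_v$ for $Y=(Y_0,\dots,Y_p)$. Insert $\cQ_\gamma$ next to $\psi_v$ in $\cQ_\theta\Phi_Y$, and move it to the left with \eqref{e.YB}. This gives
\[
\Gamma(\gamma-v)\,\cQ_\theta\Phi_Y=\cQ_\gamma\,\E\Phi_{\tilde Y},\qquad\tilde Y_0=Y_0,\quad\tilde Y_j=Y_j+G_jY_{j-1}\quad(1\le j\le p+1),
\]
with $Y_{p+1}=0$ and independent copies $G_j$ of $G$. By \eqref{e.chain}, one such step multiplies the mean overlap by $\Gamma(\theta-w)\Gamma(\gamma-v)/(\Gamma(\theta-v)\Gamma(\gamma-w))$. Starting from $Y=(1)$, the steps with $\gamma_1,\dots,\gamma_n$ produce \eqref{e.strictweak}. This proves the first statement.

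On a strip of width $\eta$ around the imaginary axis, the proof of Lemma~\ref{l.continuation} gives $|O_Y|\le C\prod_j(Y_j+Y_j^{-1})^{k\eta}$, locally uniformly in $(v,w)$. This is integrable for small $\eta$, so the identity extends to that strip. In the second region, Lemma~\ref{l.crossed} involves only powers of the $Y_j$ with nonnegative real part. So $\E_\gamma[\Ca\, O_Y]$ is holomorphic there, and the identity extends again.
\end{proof}

\section{Uniform bounds on the series}

In this section $0<\eps\le\frac1{10}$. We say that $(v,w)$ is in \emph{standard position} if $\Re v_i\in[-2\eps,-\eps]$ and $\Re w_i=\eps$. In Lemma~\ref{l.crossed} we take $c_l=-\eps+2\eps l/m$. For a scheme, $P$ denotes the collection of entries of $v$, of $w$, and of the free tuples. It has at most $(m+1)k$ members, and each $\mu_l$ is a signed sum of point masses at distinct members of $P$.

For a finite collection $P'$ of complex numbers, the following quantity counts close pairs:
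\[
\cN(P')=\sum_{j\in\Z}\#\{z\in P':j\le\Im z<j+1\}^2 .
\]
According to whether half of the $w_i$ have $|\Im w_i|\le k^{1/3}$ or not, we get
\begin{equation}\label{e.fivethirds}
\cN(w)+\sum_{i=1}^k(\Im w_i)^2\ge ck^{5/3}.
\end{equation}

\subsection{The energy estimate}
Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2\big((0,\infty),\frac{d\sigma}{\sigma(e^\sigma-1)}\big)$, and put $q_l(\sigma)=\int e^{-\mathrm i\sigma\Im z}\mu_l(dz)$.

\begin{proposition}\label{p.energy}
For each $m$ there is $\eps_0(m)>0$ such that the following holds for $\eps\le\eps_0(m)$. For all $k$, all lists admissible on $|\Re z|<\frac12$, and all $(v,w)$ in standard position,
\[
|\m(v,w)|^{1/2}|O(v,w)|\le C^ke^{-c\cN(w)}\max_{\mathrm{schemes}}\int\exp\Big(\sum_{l=1}^m\Big[\int\log|\varphi_l|\,d\mu_l-\frac14\|q_l\|^2\Big]\Big)\prod_{\mathrm{free}}|d\lambda|.
\]
The constants $C,c>0$ depend only on $m$ and $\eps$.
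\end{proposition}

\begin{proof}
We use \eqref{e.mhalf} and \eqref{e.crossed}. There are at most $4^{mk}$ schemes, so fix one. Constants with subscript $m$ do not depend on $\eps$.

We first bound the gamma factors. Malmst\'en's integral for $\log\Gamma$ gives, for measures of mass zero,
\[
B(\mu_i,\mu_j)=(q_i+d_i^-,\,q_j+d_j^+),\qquad d_l^\pm(\sigma)=\int\big(e^{\pm\sigma\Re z}-1\big)e^{-\mathrm i\sigma\Im z}\mu_l(dz).
\]
For $|x|,|x'|\le2\eps$, the function $(e^{\sigma x}-1)(e^{\sigma x'}-1)/(\sigma(e^\sigma-1))$ and its first two derivatives are $O(\eps^2e^{-\sigma/2})$. After two integrations by parts, its integral against $\cos(\sigma y)$ is $O(\eps^2/(1+y^2))$. Summing over pairs of points gives $\|d_l^\pm\|^2\le C\eps^2\cN(P)$. Also
\[
\Re\sum_{i<j}(q_i,q_j)-\frac12\Big\|\sum_lq_l\Big\|^2=-\frac12\sum_l\|q_l\|^2.
\]
Bounding the mixed terms by Cauchy--Schwarz, we obtain
\begin{equation}\label{e.loss}
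\Re\Big[\sum_{i<j}B(\mu_i,\mu_j)-\frac12B(\mu,\mu)\Big]\le-\frac14\sum_l\|q_l\|^2+C_m\eps^2\cN(P).
\end{equation}

Next consider one determinant $\Ca(\alpha,\alpha')$ in \eqref{e.crossed}, of size $r$. Some line $\Re z=x$ separates $\alpha$ from $\alpha'$ and is at distance at least $\eps/m$ from both. Since $1/(\alpha'_j-\alpha_i)=\int_0^\infty e^{-\sigma(\alpha'_j-x)}e^{-\sigma(x-\alpha_i)}d\sigma$, the Cauchy--Schwarz inequality for Gram determinants gives $|\Ca(\alpha,\alpha')|^2\le\mathsf G(x-\alpha)\mathsf G(\alpha'-x)$, where
\[
\mathsf G(z)=\det\Big[\frac1{z_i+\bar z_j}\Big]=\prod_i\frac1{2\Re z_i}\prod_{i<j}\Big(1-\frac{4\Re z_i\Re z_j}{|z_i+\bar z_j|^2}\Big).
\]
Here $\eps/m\le\Re z_i\le4\eps$. So a pair with $|\Im(z_i-z_j)|\le\eps$ contributes at most $1-4/(65m^2)$, and every other pair at most $1$. Cutting unit intervals into $\lceil1/\eps\rceil$ parts shows that there are at least $\eps\cN(z)/4-r/2$ pairs of the first kind. The collection $P$ is a union of at most $(m+1)2^m$ tuples, each of which appears in some determinant. Hence
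\begin{equation}\label{e.gain}
\prod_I\prod_{l\in I}|\Ca(\lambda^{I,l-1},\lambda^{I,l})|\le C^k\exp\big(-c_m\eps\,\cN(P)\big).
\end{equation}
Combine \eqref{e.loss} and \eqref{e.gain}, with $\eps\le c_m/(2C_m)$, and use $\cN(P)\ge\cN(w)$.
\end{proof}

We may take $\eps_0(m)$ decreasing in $m$. With the notation of Section~\ref{s.random}, define
\begin{equation}\label{e.Ttheta}
T_k^\theta(Y,Y')=\int_{\Re w=\eps}\int_{\Re v=-2\eps}\m(v,w)\frac{\e(w)}{\e(v)}O_Y(v,w)O_{Y'}(v,w)[dv][dw],\qquad U_\theta=\sum_{k\ge0}T^\theta_k.
\end{equation}
By \eqref{e.crude} these overlaps grow at most exponentially in vertical strips, while $\e(w)/\e(v)$ has Gaussian decay. So $T^\theta_k$ does not depend on $\eps$.

\begin{proposition}\label{p.fixedtheta}
Fix $\theta$, $n$, and $\eps\le\eps_0(n+1)$. The sum over $k$ of the integrals of absolute values in \eqref{e.Ttheta} is at most $C\exp(C\log^{5/2}(2+\Sigma Y+\Sigma Y'))$. The function $U_\theta$ is continuous on $\{Y,Y'\ge0:Y_0,Y_0'>0\}$.
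\end{proposition}

\begin{proof}
In every scheme the exponents $\Re(\Sigma\lambda^l-\Sigma\lambda^{l-1})$ of the masses are nonnegative, with sum $3\eps k$. Every free variable $\lambda$ carries a positive power of $\Gamma(\theta-\lambda)$. So Proposition~\ref{p.energy} gives
\[
|\m|^{1/2}|O_Y|\le C^k(1+\Sigma Y)^{k}\exp\Big(C\sum_i|\Im v_i|-c\cN(w)\Big).
\]
By \eqref{e.fivethirds}, the $k$th integral is at most $C^k(1+\Sigma Y)^k(1+\Sigma Y')^ke^{-ck^{5/3}}$, and the first claim follows.

Suppose the $l$th mass tends to zero. The schemes with $V_I\neq\emptyset$ for some $I\ni l$ carry a positive power of that mass, so they tend to zero. The other schemes make up \eqref{e.crossed} for the list without $\varphi_l$. Continuity follows by dominated convergence.
\end{proof}

\subsection{Bounds uniform in $\theta$}\label{s.uniform}
For the rest of this section assume $\min\operatorname{supp}f=\max\operatorname{supp}g=0$, so that $c_0=0$, and take $\eps\le\eps_0(m\vee m')$. For $f=\sum_lu_l\delta_{x_l}$ and large $\theta$, put $n_l=\lfloor\theta x_l\rfloor$. Let $Y^\theta$ have the entries
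\begin{equation}\label{e.Ytheta}
Y^\theta_{n_l}=u_l(\theta-\tfrac12)^{n_l}
\end{equation}
and zeros elsewhere. Define $Y'^\theta$ from $\check g$ in the same way. Then $O_{Y^\theta}$ is the overlap of the $m$ functions
\[
\varphi_l(z)=u_l^z\Big((\theta-\tfrac12)^z\,\frac{\Gamma(\theta-z)}{\Gamma(\theta)}\Big)^{n_l}.
\]
From now on constants may depend on $f,g,t,\eps,M$, but not on $\theta$, $k$, or the parameters $H,J$ below.

Let $\Psi$ be the digamma function and $\Omega(y)=\theta\log(\Gamma(\theta)/|\Gamma(\theta+\mathrm iy)|)$. This is even, and for $y\ge0$,
\begin{equation}\label{e.Omega}
\tfrac12(y\wedge\theta)\le\Omega'(y)=\theta\sum_{j\ge0}\frac{y}{(\theta+j)^2+y^2}\le2y.
\end{equation}
In any fixed strip $\Psi'(\theta-z)=O(1/\theta)$, and so
\begin{equation}\label{e.phibound}
\log|\varphi_l(z)|=-\frac{n_l}\theta\,\Omega(\Im z)+O(1+|\Im z|),\qquad\Big|\frac{\varphi_l(z+1)}{\varphi_l(z)}\Big|\le C.
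\end{equation}
Also $\varphi_l(z)\to u_l^ze^{x_lz^2/2}$ locally uniformly. By Lemma~\ref{l.continuation},
\begin{equation}\label{e.Oconverges}
O_{Y^\theta}\to O^f\quad\text{pointwise as }\theta\to\infty.
\end{equation}

\begin{proposition}\label{p.withroots}
There are $\theta_0$ and $H_0$ such that the following holds for $\theta\ge\theta_0$ and $H\ge H_0$. For $(v,w)$ in standard position, and any $J$ roots with $|\Re\zeta|\le M+3$,
\begin{multline*}
\log\big(|\m(v,w)|^{1/2}|O_{Y^\theta}(v,w\mid\mathcal R)|\big)\le C(kH+H^3)+CJ(k+J)\log(2+J)-c\cN(w)\\
+C\sum_{z\in v\cup w}|\Im z|+x_1\sum_{i}\big((\Im v_i)^2-H^2\big)_+.
\end{multline*}
\end{proposition}

\begin{proof}
First let $J=0$. Write $\Omega=\Omega_1+\Omega_2$ with $\Omega_1(y)=\Omega(|y|\wedge H)$, and insert \eqref{e.phibound} into Proposition~\ref{p.energy}. We regard $\Omega_1,\Omega_2$ as functions of $z$ through $\Im z$.

The function $\Omega_1$ is $2H$-Lipschitz and constant outside $[-H,H]$. Its convolution $\tilde\Omega_1$ with the standard Gaussian density differs from it by $O(H)$. Since $\mu_l$ has mass zero and $\sigma(e^\sigma-1)e^{-\sigma^2}\le C\sigma^2$, Fourier inversion and Cauchy--Schwarz give
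\[
\Big|\int\tilde\Omega_1\,d\mu_l\Big|\le C\|q_l\|\,\|\Omega_1'\|_{L^2(\R)}\le C\|q_l\|H^{3/2}.
\]
So $\Omega_1$ contributes at most $\frac14\sum_l\|q_l\|^2+C(kH+H^3)$ to the exponent.

For $\Omega_2\ge0$, sum by parts in $l$. The gaps $(n_l-n_{l+1})/\theta$ are bounded below, so
\[
-\sum_l\frac{n_l}\theta\int\Omega_2\,d\mu_l\le x_1\sum_i\Omega_2(\Im v_i)-c\sum_{\lambda\text{ free}}\Omega_2(\Im\lambda).
\]
By \eqref{e.Omega}, $\frac12(H\wedge\theta)(|y|-H)_+\le\Omega_2(y)\le(y^2-H^2)_+$. The error in \eqref{e.phibound} adds $O(1+|\Im z|)$ for each $z\in P$. If $H_0$ and $\theta_0$ are large, each free variable therefore integrates to at most $e^{CH}$. This proves the case $J=0$.

Now let $J\ge1$, and suppose first that the $j$th root lies on one of the lines $\Re\zeta=\pm(M+3+j/J)$. By continuity we may assume that the imaginary parts are distinct. Apply Lemma~\ref{l.roots}(b) with $\cS'=\{|\Re z|<\frac12\}$. There are $m^J$ terms, and by \eqref{e.phibound} their coefficients are at most $C^J(1+J)^{J^2}$. In $O^\ell$, a root with label $l$ multiplies $\Xi$ by
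\[
\prod_i\frac{v_i-\zeta-1}{\lambda^{l-1}_i-\zeta-1}\cdot\frac{w_i-\zeta}{\lambda^l_i-\zeta}.
\]
The denominators have modulus at least $1$, so the two fractions are at most $1+|v_i-\lambda_i^{l-1}|$ and $1+|w_i-\lambda_i^l|$. All the roots together contribute at most $\prod_{z\in P}(2+|\Im z|)^{4J}$. By
\begin{equation}\label{e.power}
(2+|y|)^p\le p^p\,e^{2+|y|},
\end{equation}
this is a factor $\exp(CkJ\log(2+J))$ together with another error $O(1+|\Im z|)$ for each $z\in P$. The argument for $J=0$ now gives the stated bound.

That bound does not depend on the roots. By \eqref{e.crude}, $O_{Y^\theta}(v,w\mid\mathcal R)$ grows at most exponentially in each root. The Phragm\'en--Lindel\"of principle, applied to one root at a time, extends the bound to the region between the lines.
\end{proof}

\begin{theorem}\label{t.uniform}
For $\theta\ge\theta_0$ and all $k$, we have $|T_k^\theta(Y^\theta,Y'^\theta)|\le C\exp(-ck^{5/3})$. The integrals defining $T_k(f,g)$ converge absolutely, and $T^\theta_k(Y^\theta,Y'^\theta)\to T_k(f,g)$ as $\theta\to\infty$.
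\end{theorem}

\begin{proof}
Let $H=H_0k^{0.51}$ and $A=4L+1$. We separate low and high variables with the entire function
\[
\chi(z)=\sqrt{A/\pi}\int_{-H/2}^{H/2}e^{A(z-\mathrm i\sigma)^2}d\sigma.
\]
For $|\Re z|\le M+1$ and $y=\Im z$, we have $|\chi|\le Ce^{-A(|y|-H/2)_+^2}$ and $|1-\chi|\le Ce^{-A(H/2-|y|)_+^2}$. Hence
\begin{equation}\label{e.chi}
|\chi(z)|\,e^{L(y^2-H^2)_+}\le C,\qquad|1-\chi(z)|\,e^{-ty^2/4}\le Ce^{-cH^2}.
\end{equation}

Insert $1=\chi(v_i)+(1-\chi(v_i))$ in \eqref{e.Ttheta} for each $i$. Move each variable that carries $1-\chi$ to the line $\Re v_i=-\eps-M$. The only poles crossed are those of the sine determinant in \eqref{e.m}, at $v_i=w_j-n$ with $1\le n\le M$. A residue deletes one row and one column of that determinant. We obtain at most $(Mk+2)^k$ terms. Fix one, in which $k_0$ variables stay on $\Re v=-2\eps$, $k_1$ lie on the new line, and $k_2$ are at residues. Put $k'=k_0+k_1$ and $k''=k_1+k_2$.

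Let $v'\in\C^{k'}$ consist of the variables of the first kind, together with those of the second kind shifted by $+M$. Let $w'\in\C^{k'}$ consist of the $w_j$ not used in residues. Then $(v',w')$ is in standard position. By Lemma~\ref{l.roots}(a), each overlap at $(v,w)$ equals the overlap at $(v',w'\mid\mathcal R)$. Here $\mathcal R$ contains $v_i,\dots,v_i+M-1$ for each variable of the second kind, and $w_j-n,\dots,w_j-1$ for each residue. Thus $J\le Mk''$.

The remaining minor of the sine determinant is, up to sign, the sine determinant of $(v',w')$. To compare $\Ca(v,w)$ with $\Ca(v',w')$ we use Cauchy's product formula. Each factor changed by a shift changes by a bounded ratio, because shifted and unshifted entries of $v'$ lie on different lines. Each factor involving a residue is at most $C(2+|\Im z|)(2+|\Im z'|)$, where $z,z'$ are its two variables. By \eqref{e.power},
\[
|\Ca(v,w)|\le|\Ca(v',w')|\exp\Big(Ckk''\log(2k)+C\sum_{z\in v\cup w}(1+|\Im z|)\Big).
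\]

Apply Proposition~\ref{p.withroots} to both overlaps. The integrand is at most
\[
\exp\big(C(kH+H^3)+Ckk''\log(2k)-c\cN(w')\big)
\]
times one factor for each integration variable. Writing $y$ for its imaginary part, these factors are as follows.
\begin{itemize}
\item An entry of $w'$ gives $e^{C|y|-t\eps y^2/2}$. By \eqref{e.chi}, so does a variable of the first kind.
\item A variable of the second kind gives $|1-\chi|\,e^{C|y|+Ly^2-tMy^2/2}$, which is at most $|1-\chi|\,e^{C|y|-ty^2/2}$ by the choice of $M$.
\item An entry $w_j$ used in a residue gives $|1-\chi|\,e^{C|y|-ty^2/2}$, since $|\e(w_j)/\e(w_j-n)|\le Ce^{-tny^2/2}$.
\end{itemize}
By \eqref{e.chi} and \eqref{e.fivethirds}, the integral is at most
\[
\exp\Big(C(kH+H^3)-c\,k'^{5/3}-k''\big(cH^2-Ck\log(2k)\big)\Big).
\]
For large $k$ the last bracket exceeds $k$, while $kH+H^3=O(k^{1.53})$. Since $k'+k''\ge k$, the bound is at most $Ce^{-ck^{5/3}}$. Summing over the terms proves the first claim.

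Finally, repeat the argument for fixed $k$ with $\chi$ replaced by $0$. This writes $T_k^\theta$ on the contours of \eqref{e.Tk}, and dominates the integrand by an integrable function independent of $\theta$. The remaining claims follow from \eqref{e.Oconverges}.
\end{proof}

\section{The KPZ limit and the proof of Theorem~\ref*{t.main}}

We now identify $U_\theta$ as a Laplace transform and let $\theta\to\infty$. For independent standard Brownian motions $B_1,\dots,B_n$, define the O'Connell--Yor partition functions \cite{OY}
\[
\mathsf Z_j(x)=e^{-\theta x}\int_{0=s_j<\dots<s_1<s_0=x}\exp\Big(\sum_{p=1}^j\big(B_p(s_{p-1})-B_p(s_p)\big)\Big)ds_1\cdots ds_{j-1}.
\]
Let $f_Y=Y_0\delta_0+\sum_{j\ge1}Y_j\mathsf Z_j(x)\mathbf 1_{x>0}\,dx$. Let $g_{Y'}$ be the reflection of an independent copy of $f_{Y'}$. Both are taken independent of the white noise.

\begin{proposition}\label{p.theta}
For $\theta\ge2$ and $Y,Y'\ge0$ with $Y_0,Y_0'>0$,
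\[
\E\exp\big(-e^{t/24}\langle f_Y,Z_tg_{Y'}\rangle\big)=U_\theta(Y,Y').
\]
\end{proposition}

To prove it, we use the log-gamma polymer with
\[
T=N,\qquad b=\sqrt{2N/t},\qquad a_i=-b,\qquad b_j=\begin{cases}b&0\le j\le N,\\ \theta&\text{otherwise,}\end{cases}
\]
and with sinks $f_{N+j}=Y_j$ and sources $g_{-j}=Y_j'$. Put $\beta=e^{\Psi(b)}=b-\frac12+\frac1{24b}+O(b^{-2})$.

\begin{lemma}\label{l.limit}
As $N\to\infty$, $\beta^{2N+1}\cZ$ converges in law to $e^{t/24}\langle f_Y,Z_tg_{Y'}\rangle$.
\end{lemma}

\begin{proof}
For $x,-y\in b^{-1}\{0,\dots,N-1\}$, put
\[
Z^N(x,y)=\beta^{2N+1-bx+by}\,Z\big((0,1-by)\to(N,N-bx)\big).
\]
Then $\beta^{2N+1}\cZ=\iint Z^N\,df_N\,dg_N$, where
\[
f_N(\{x\})=Y_0\mathbf 1_{x=0}+\beta^{bx}\sum_{j\ge1}Y_jZ\big((N+1,N-bx)\to(N+j,N)\big)
\]
and $g_N$ is defined symmetrically. The objects $Z^N,f_N,g_N$ are independent.

For a weight $\omega$ in a column with parameter $\theta$, the variable $\log(\beta\omega)$ has mean $\sim-\theta/b$ and variance $\sim1/b$. Also $\E\beta\omega\le b/(b+1)$, so the mean measures of the $f_N$ have uniform exponential tails. By Donsker's theorem, $f_N\to f_Y$ in law for the weak topology, and likewise $g_N\to g_{Y'}$.

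For $Z^N$ we use the intermediate disorder limit \cite{AKQ}. In the columns $0,\dots,N$, the variables $(2b-1)\omega-1$ have mean zero, variance $1/(2b-2)$, and bounded normalized fourth moments. Moreover $(\beta/(b-\frac12))^{2N}\to e^{t/24}$. Expand $Z^N(x_N,y_N)$ as a polynomial chaos in these variables, with space scaled by $b$ and time by $b^2$. If $(x_N,y_N)\to(x,y)$, the local limit estimates of \cite{AKQ} show that the kernels converge in $L^2$, with uniformly summable tails, to those of $e^{t/24}Z_t(x,y)$. By \cite[Theorem 2.3]{CSZ}, which allows triangular arrays, $Z^N\to e^{t/24}Z_t$ in finite-dimensional distributions. The convergence of the kernels also shows that $Z^N$ is asymptotically equicontinuous in $L^2$ on compact sets.

Every path has at least $N$ steps, so $\E Z^N(x,y)\le Cb/\sqrt N\le C$ for all $x,y$. We may therefore restrict $f_N$ and $g_N$ to a compact set, and move their mass to a finite grid, with an error that is small in $L^1$. The lemma follows.
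\end{proof}

The next lemma turns the averaged form of \eqref{e.loggamma} into a Fredholm series. It is proved in Appendix~\ref{a.fredholm}. For $u>0$ and $\gamma,\gamma'\in(\theta,\infty)^n$, let
\[
F(z)=(u\beta^{2N+1})^z\,\Gamma(b-z)^{N+1}R_\gamma(z)R_{\gamma'}(z),\qquad\phi(z)=\frac{F(z)}{\Gamma(z-a)}.
\]

\begin{lemma}\label{l.fredholm}
If $N\eps\ge1$, $b\ge2$, and $c<-b$, then
\begin{equation}\label{e.fredholm}
\int_{(c+\mathrm i\R)^N}\Gamma(a-\lambda)\frac{F(\lambda)}{F(a)}s(\lambda)[d\lambda]=\sum_{k\ge0}\int_{(\eps+\mathrm i\R)^k}\int_{(-2\eps+\mathrm i\R)^k}\m(v,w)\frac{\phi(w)}{\phi(v)}[dv][dw].
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p.theta}]
Call the left side $V(Y,Y')$. Fix $u>0$ and $\eps\le\eps_0(n+1)$. Take $Y$ and $Y'$ random and independent as in Section~\ref{s.random}, with parameters $\gamma$ and $\gamma'$. Average Theorem~\ref{t.loggamma} using Proposition~\ref{p.random}(b). Fubini's theorem applies for the following reason. By \eqref{e.chain}, $\Gamma(a-\lambda)O_Y(a,\lambda)$ is the transform of a function between $0$ and $W_1\psi_a$, so it is bounded in $L^2$ uniformly in $Y$, and $\Gamma(b-\lambda)^{N+1}/\Gamma(a-\lambda)$ is bounded. We find that $\E_\gamma\E_{\gamma'}\E\exp(-u\beta^{2N+1}\cZ)$ equals the left side of \eqref{e.fredholm}.

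We take the limit of the right side. Let $p_N(z)=\beta^{(2N+1)z}\Gamma(b-z)^{N+1}\Gamma(b+z)^{-N}$. Since $-(2N+1)\Psi''(b)\to t$, Taylor expansion gives $p_N(w)/p_N(v)\to\e(w)/\e(v)$. For a bound, take scalars $v,w$ on the two lines, and join them by two horizontal segments and a segment of the imaginary axis. On the axis $|p_N(\mathrm iy)|=|\Gamma(b+\mathrm iy)|$, whose logarithmic derivative has modulus at most $2$. On the horizontal segments, the inequality $\Re\Psi(x+\mathrm iy)\ge\Psi(x)+\frac12\log(1+y^2/x^2)$ gives
\[
\Re(\log p_N)'(z)\le C-N\log\big(1+(\Im z)^2/4b^2\big).
\]
Hence, uniformly in large $N$,
\[
|p_N(w)/p_N(v)|\le C\,e^{2|\Im(v-w)|}\big(1+(\Im v)^2\big)^{-1}.
\]
The ratio $R_\gamma(w)/R_\gamma(v)$ grows at most polynomially in $|v-w|$, and $1/\sin\pi(v-w)$ decays like $e^{-\pi|\Im(v-w)|}$. So the right side of \eqref{e.fredholm} is the Fredholm series of a kernel bounded by $C(1+|v|^2)^{-1}$. By Hadamard's inequality and dominated convergence, it tends to the same series with $\phi(z)=u^z\e(z)R_\gamma(z)R_{\gamma'}(z)$.

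By Propositions~\ref{p.random}(b) and~\ref{p.fixedtheta}, that series is $\E_\gamma\E_{\gamma'}U_\theta(uY,Y')$. Together with Lemma~\ref{l.limit}, this gives
\[
\E_\gamma\E_{\gamma'}\big[V(uY,Y')-U_\theta(uY,Y')\big]=0\qquad\text{for all }\gamma,\gamma'.
\]
The function $V$ is bounded and continuous. By Proposition~\ref{p.fixedtheta}, the difference is continuous and moderate. Proposition~\ref{p.random}(a), applied first in $Y$ and then in $Y'$, shows that it vanishes when all masses are positive. By continuity it vanishes for all $Y,Y'\ge0$ with $Y_0=Y_0'=1$. Rescaling $Y$ and $Y'$ affects $V$ and $U_\theta$ only through the product of the two factors, and $u$ was arbitrary. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We first reduce to the setting of Section~\ref{s.uniform}. Replace each atom $u\delta_x$ of $f$ by $ue^{c_0x+tc_0^2/2}\delta_{x+tc_0}$, and each atom $u\delta_y$ of $g$ by $ue^{-c_0y}\delta_y$. By \eqref{e.shear} the left side of \eqref{e.main} is unchanged. On the right side this is the substitution $z\mapsto z+c_0$ in all variables. A common translation of $f$ and $g$ changes neither side, as it multiplies $O^f$ and $O^{\check g}$ by reciprocal factors. So we may assume $\min\operatorname{supp}f=\max\operatorname{supp}g=0$.

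Take $Y^\theta$ and $Y'^\theta$ as in \eqref{e.Ytheta}. By Theorem~\ref{t.uniform}, $U_\theta(Y^\theta,Y'^\theta)\to\sum_kT_k(f,g)$, and the $T_k$ obey the stated bound. Since $Z_t$ is bounded and continuous in $L^1$, the map $(f,g)\mapsto\langle f,Z_tg\rangle\in L^1$ is continuous under weak convergence of finite measures. By Proposition~\ref{p.theta}, it remains to show that $f_{Y^\theta}\to f$ weakly in probability. The argument for $g$ is the same.

Put $\vartheta=\theta-\frac12$, and let $j=n_l$ with $x_l>0$. The mean of the random measure $\vartheta^j\mathsf Z_j(x)dx$ is the gamma law of shape $j$ and rate $\vartheta$, which tends to $\delta_{x_l}$. The second moment of its total mass is $\E e^S$, where $S$ is the time that two independent Poisson processes of rate $\vartheta$ spend at a common level below $j$. If $\nu$ is the number of such levels, then $\E e^S=\E(1-\frac1{2\vartheta})^{-\nu}$. Now $\nu\le j$, and $\nu$ is at most the number of visits of a simple random walk to the origin in $2j$ steps. So $\nu/\vartheta$ is bounded and tends to zero in probability, and $\E e^S\to1$. Thus the total mass tends to $1$ in $L^2$, and $\vartheta^j\mathsf Z_j(x)dx\to\delta_{x_l}$ in probability. Summing over $l$ completes the proof.
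\end{proof}

\appendix

\section{Proof of the Fredholm identity}\label{a.fredholm}

Here we prove Lemma~\ref{l.fredholm}. Identities of this kind were obtained in \cite{IMS2,IMS3} by a sequence of contour shifts. We need the extra factors $R_\gamma R_{\gamma'}$, so we give a direct proof, which uses one shift. The last step follows \cite{BCR,OO}.

\begin{proof}[Proof of Lemma~\ref{l.fredholm}]
Let $\eta=3\eps$. By Stirling's formula, $|\phi(x+\mathrm iy)|\asymp|y|^{p-(2N+1)x}e^{-\pi|y|/2}$ for large $|y|$, with a constant $p$. So for scalars with $\max a<\Re v$ and $\Re w=\Re v+\eta<\theta$,
\begin{equation}\label{e.kernelbound}
\Big|\frac{\phi(w)}{\phi(v)\sin\pi(v-w)}\Big|\le C(1+|v|)^{-2}e^{-|\Im(v-w)|}.
\end{equation}
Both sides of \eqref{e.fredholm} are therefore continuous in $a$. We may assume that the $a_i$ are distinct and within $\frac1{20}$ of $-b$. By \eqref{e.kernelbound} we may also translate the two lines together, to $\Re v=x_0:=\max a+\frac1{10}$ and $\Re w=x_0+\eta$.

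Let $\mathcal H$ be the Hardy space $H^2$ of the half-plane $\Re z<x_0$. For $h\in\mathcal H$, with scalar $v$ and $w$ on these lines, put
\[
\mathcal Ah(w)=\phi(w)\int\frac{\pi}{\sin\pi(v-w)}\frac{h(v)}{\phi(v)}[dv],\qquad\mathcal Kh(z)=\int\frac{\mathcal Ah(w)}{w-z}[dw].
\]
By \eqref{e.kernelbound}, $\mathcal K$ is an absolutely convergent integral of rank one operators, so it is trace class. The same formula defines an operator on $L^2(x_0+\mathrm i\R)$ with range in $\mathcal H$. By \eqref{e.m} and Andr\'eief's identity, the right side of \eqref{e.fredholm} is $\det(I+\mathcal K)$.

Let $\mathcal Vh(z)=r(z)h(z-1)$, where $r(z)=\phi(z)/\phi(z-1)$. The function $r$ is rational, is $O(|z|^{-2N-1})$, and has no pole in $\Re z\le x_0+\eta$. By Cauchy's formula $\mathcal Vh(z)=\int(w-z)^{-1}\mathcal Vh(w)[dw]$. This exhibits $\mathcal V$ as an integral of rank one operators, so it is trace class. Also $\|\mathcal V^j\|\le\prod_{i<j}\sup_{\Re z\le x_0-i}|r(z)|$, so its spectral radius is zero. Hence $\det(I+\mathcal V)=1$.

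In $\mathcal Ah$, move the $v$-line one unit to the left. We cross the poles $v=w-1$ and $v=a_j$, and the shifted integral is $-\mathcal A\mathcal Vh(w)$. Thus
\[
\mathcal Ah(w)+\mathcal A\mathcal Vh(w)=-\mathcal Vh(w)+\sum_{j=1}^Nh(a_j)\,\epsilon_j(w),\qquad\epsilon_j(w)=\frac{\pi\,\phi(w)}{\phi'(a_j)\sin\pi(a_j-w)}.
\]
It follows that $(I+\mathcal K)(I+\mathcal V)-I$ has rank at most $N$, and that
\[
\det(I+\mathcal K)=\det\Big[\delta_{ij}+\int\frac{\epsilon_j(w)}{w-a_i}[dw]\Big]_{i,j=1}^N.
\]
The function $\epsilon_j$ is holomorphic on $\Re w\le x_0+\eta$, and $\epsilon_j(a_i)=-\delta_{ij}$. Moving the $w$-line to $\Re w=c$ therefore cancels $\delta_{ij}$. By Andr\'eief's identity and \eqref{e.m},
\[
\det(I+\mathcal K)=\frac1{\prod_j\phi'(a_j)}\int_{(c+\mathrm i\R)^N}\m(a,\lambda)\,\phi(\lambda)\,[d\lambda].
\]
Since $\prod_j\phi'(a_j)=F(a)s(a)$ and $\phi(\lambda)=F(\lambda)/\Gamma(\lambda-a)$, this is the left side of \eqref{e.fredholm}.
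\end{proof}

\end{document}
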